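# Descent of log canonical boundaries: reductive quotients and int-amplified endomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the quotient of a singularity of log canonical type by a reductive group is of log canonical type. This answers a question of Braun, Greb, Langlois and Moraga. We also prove that every normal projective variety with an int-amplified endomorphism is of Calabi–Yau type. This settles the Broustet–Gongyo conjecture with no assumption on the singularities.

## 1. Introduction

All varieties are irreducible and quasi-projective over $\mathbb C$. A normal variety $X$ is of *lc type* if locally it carries an effective $\mathbb Q$-divisor $\Delta$ such that $(X,\Delta)$ is log canonical (lc). It is of *Calabi–Yau type* if there is a global such $\Delta$ with $K_X+\Delta\sim_{\mathbb Q}0$. We do not require $X$ to be proper in this definition.

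Fujino [Fuj99, Theorem 0.2 and §3] used Kawamata's positivity theorem to control the singularities of the target of a proper morphism. His method is to construct a boundary on the source that makes the log canonical class trivial along the fibres, push it down by the canonical bundle formula, and replace the remaining part by a general divisor. We apply this method to two problems in which no suitable fibration or boundary is given.

### Reductive quotients

Boutot [Bou87] proved that reductive quotients preserve rational singularities. Braun, Greb, Langlois and Moraga [BGLM24] proved that they preserve klt type, and Zhuang [Zhu24] extended this to pure subrings.

The lc case is [BGLM24, Question 8.5]. Godfrey and Murayama [GM22, Corollary B] answered it when the canonical divisor of the quotient is Cartier. Takagi and Yamaguchi [TY, Theorem 1.4] obtained a further partial result. We answer the question in general.

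**Theorem A.** *Let a reductive group $G$ act on a normal affine variety $Y$ of lc type. Then $Y/\!/G$ is of lc type.*

**Corollary A′.** *Let a reductive group $G$ act on a normal projective variety $Y$ of Calabi–Yau type. Let $L$ be an ample $G$-linearized line bundle with $Y^{ss}(L)\neq\emptyset$. Then $Y^{ss}(L)/\!/G$ is of Calabi–Yau type.*

There are two obstacles: the boundary on $Y$ need not be invariant, and $Y\to Y/\!/G$ need not be proper. We remove both by multiplying $Y$ by a suitable Fano $G$-manifold. A geometric quotient of an open subset of the product is then of Calabi–Yau type and projective over $Y/\!/G$. Fujino's method applies to it, with the b-semiampleness theorem of [BFMT25] in place of Kawamata's theorem. We do not treat arbitrary pure subrings [Zhu24, Question 2.11].

### Endomorphisms

A surjective endomorphism $f$ of a projective variety is *int-amplified* if $f^*H-H$ is ample for some ample Cartier divisor $H$. This includes *polarized* endomorphisms, for which $f^*H\sim qH$ with $q>1$.

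Broustet and Gongyo [BG17, Conjecture 1.2] conjectured that every normal projective variety with a polarized endomorphism is of Calabi–Yau type. They proved this for surfaces and Mori dream spaces, and further cases were proved in [Yos21, Men23, CZ25]. The best previous result is due to Yoshikawa [Yos26, Corollary 1.3]. It covers int-amplified endomorphisms of varieties that are $\mathbb Q$-Gorenstein or of klt type. We prove the full conjecture.

**Theorem B.** *Let $f$ be an int-amplified endomorphism of a normal projective variety $X$, with ramification divisor $R$. Let $B\ge0$ be a $\mathbb Q$-divisor with $R+B-f^*B\ge0$. Then there is a $\mathbb Q$-divisor $\Theta\ge B$ such that $(X,\Theta)$ is lc and $K_X+\Theta\sim_{\mathbb Q}0$. In particular, taking $B=0$, the variety $X$ is of Calabi–Yau type.*

When $K_X+B$ is $\mathbb Q$-Cartier, this is [Yos26, Theorem 1.2]. Iterating the canonical bundle formula for $f$ produces an infinite boundary, the ramification series studied in [Yos26]. Yoshikawa makes it finite using equivariant birational models and induction on dimension. We use instead the following compactness theorem, which involves no dynamics. Here $A_X$ denotes log discrepancy.

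**Theorem C.** *Let $X$ be a $\mathbb Q$-factorial klt variety. Let $D_1,D_2,\dots$ be effective $\mathbb Q$-divisors, and let $\lambda_j>0$ be real numbers with $\sum_j\lambda_j=1$. Suppose that*
$$\sum_j\lambda_j\operatorname{ord}_E(D_j)\le A_X(E)$$
*for every prime divisor $E$ over $X$. Then there is a single integer $M$ such that*
$$\min_{j\le M}\operatorname{ord}_E(D_j)\le A_X(E)$$
*for every prime divisor $E$ over $X$.*

The proofs of Theorems B and C do not use b-semiampleness or the results of [Yos26].

## 2. Anticanonical forms and descent

Let $X$ be normal of dimension $n$. A *form of weight $m\ge 1$* is a nonzero element
$$s\in\big(\textstyle\bigwedge^n\Omega_{\mathbb C(X)}\big)^{\otimes(-m)}.$$
It defines a $\mathbb Q$-divisor $\Delta_s=\frac1m\operatorname{div}_X(s)$ with $K_X+\Delta_s\sim_{\mathbb Q}0$, and every such $\mathbb Q$-divisor arises in this way. The log discrepancy of $(X,\Delta_s)$ along a prime divisor $E$ over $X$ is
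$$a(E,s)=a(E,\Delta_s)=1-\tfrac1m\operatorname{ord}_E(s),$$
where the order is computed on a model containing $E$.

We call $s$ *regular* if $\Delta_s\ge0$. We call $s$, or $\Delta_s$, *sub-lc* if $a(E,s)\ge0$ for all $E$ over $X$. Thus $X$ is of Calabi–Yau type exactly when it has a regular sub-lc form.

**Lemma 2.1.** *Let $s_1,\dots,s_r$ be regular forms such that $\max_i a(E,s_i)\ge0$ for every $E$ over $X$. Replace them by powers of a common weight $m$. Then a general linear combination of them is regular and sub-lc.*

*In particular, an affine variety of lc type is of Calabi–Yau type.*

*Proof.* On a suitable resolution, the divisors of the linear combinations have the form $F+M$. Here $F$ is fixed and has simple normal crossing (snc) support, and $M$ moves in a free system. The coefficients of $F$ may be negative, and by hypothesis they are at most $m$. By Bertini's theorem, for general $M$ the divisor $\frac1m(F+M)$ has snc support and coefficients at most $1$.

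If $X$ is affine of lc type, cover it by finitely many principal open sets $X_{h_i}$ carrying regular sub-lc forms $s_i$. Apply the first part to the forms $h_i^ks_i$ with $k\gg0$. ∎

The next lemma is the canonical bundle formula for finite maps; compare [FG12, Lemma 1.1].

**Lemma 2.2.** *Let $f:X'\to X$ be a finite surjective morphism of normal varieties, of degree $d$ and with ramification divisor $R$.*

1. *A form $s$ on $X$ is sub-lc if and only if $f^*s$ is. If $f^*s$ is regular, so is $s$.*
2. *For every sub-lc form $s$ on $X'$, there is a sub-lc form on $X$ whose divisor is $\frac1d f_*(\Delta_s+R)$.*

*In particular, if $X'$ is of Calabi–Yau type, so is $X$.*

*Proof.* Let $F$ run over the divisors above a given divisor $E$ over $X$. Write $e_F$ for the ramification indices and $d_F$ for the residue degrees. We have $a(F,f^*s)=e_F\,a(E,s)$ by [KM98, proof of 5.20], and $\Delta_{f^*s}=f^*\Delta_s-R$. This gives (1).

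For (2), write $s=\varphi\,(f^*\eta)^m$, where $\eta$ is a form of weight one on $X$. Put $s'=\operatorname{Nm}(\varphi)\,\eta^{md}$. Since $\operatorname{div}\operatorname{Nm}(\varphi)=f_*\operatorname{div}\varphi$, we get $\Delta_{s'}=\frac1df_*(\Delta_s+R)$. We also have $\operatorname{ord}_E\operatorname{Nm}(\varphi)=\sum d_F\operatorname{ord}_F\varphi$ and $\sum e_Fd_F=d$. Hence
$$a(E,s')=\frac1d\sum_F d_F\,a(F,s)\ge0.\qquad ∎$$

We also need the lc version of [Fuj99, Problem 0.1]. The original klt problem was solved by Ambro [Amb05].

**Theorem 2.3** (Bakker–Filipazzi–Mauri–Tsimerman). *Let $h:Q\to X$ be a projective morphism of normal varieties with $h_*\mathcal O_Q=\mathcal O_X$. If $Q$ is of Calabi–Yau type, so is $X$.*

See [BFMT25, Theorems 1.5 and 7.6], and also [HLS26]. We recall how this follows from b-semiampleness. On a sufficiently high smooth model $X'\to X$, the canonical bundle formula gives $K_{X'}+B'+M'\sim_{\mathbb Q}0$. The pair $(X',B')$ is sub-lc, and the pushforward of $B'$ to $X$ is effective. By [BFMT25, Theorem 1.5], $M'$ is semiample. One replaces $M'$ by a general member of its $\mathbb Q$-linear system and pushes forward.

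## 3. Reductive quotients

### Proof of Theorem A

Put $X=Y/\!/G$. The map $Y/\!/G^\circ\to X$ is finite and surjective. By Lemmas 2.1 and 2.2, we may therefore assume that $G$ is connected and nontrivial. Fix a maximal torus and a Borel subgroup $T\subset\mathsf B\subset G$, and an embedding $G\subset\mathrm{SL}_r$.

**Step 1. An invariant section.** By Lemma 2.1, $Y$ has a regular sub-lc form $s_0$, and we may take its weight $m$ to be at least $2$. The $G$-module $H^0(Y,-mK_Y)$ is rational, so $s_0$ lies in a finite-dimensional submodule $V$.

Let $\mathbb P(V)$ be the space of lines in $V$. The inclusion of $V$ defines a $G$-invariant section
$$\sigma\in H^0(Y,-mK_Y)\otimes V^\vee=H^0\big(Y\times\mathbb P(V),\ \mathcal O(-mK_Y)\boxtimes\mathcal O(1)\big).$$

**Step 2. An auxiliary Fano manifold.** For $N\ge r$, put
$$Z=\mathbb P(V)\times G/\mathsf B\times\mathbb P\big((\mathbb C^r)^{\oplus N}\big),\qquad H=-K_Z-\tfrac1m\mathcal O_{\mathbb P(V)}(1).$$
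With the natural linearizations, $H$ is an ample $G$-linearized $\mathbb Q$-line bundle. We show that it has a stable point when $N$ is large.

For a one-parameter subgroup $\lambda$ of $G$, let $\|\lambda\|$ be the largest absolute value of its weights on $\mathbb C^r$. This is invariant under conjugation and is a norm on the cocharacters of $T$. So the weights of $\lambda$ on any fixed representation are $O(\|\lambda\|)$.

Consequently, for any fixed linearized $\mathbb Q$-line bundle on a projective $G$-variety, the Hilbert–Mumford weights [MFK94, §2.1] satisfy $|\mu(z,\lambda)|\le C\|\lambda\|$, uniformly in $z$ and $\lambda$. Let $C$ be such a constant for the part of $H$ coming from $\mathbb P(V)\times G/\mathsf B$. It does not depend on $N$.

The anticanonical bundle of the last factor is $\mathcal O(rN)$, equivariantly. Take a point $z_0=[u_1:\dots:u_N]$ of that factor such that the $u_i$ span $\mathbb C^r$. Every weight of $\lambda$ on $\mathbb C^r$ occurs in $z_0$, and these weights sum to zero. Therefore $\mu^{\mathcal O(1)}(z_0,\lambda)\ge\|\lambda\|/r$.

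Fix $N\ge\max(r,C+1)$ and a point $z\in Z$ with last coordinate $z_0$. Then
$$\mu^H(z,\lambda)\ge\|\lambda\|\quad\text{for all }\lambda.\tag{3.1}$$

**Step 3. A perturbation with finite stabilizers.** Put $\mathcal Y=Y\times Z$. The use of a flag variety to perturb a linearization comes from the theory of variation of GIT [Tha96, DH98]. We prove what we need directly.

Only finitely many subtori of $T$ occur as identity components $T_y^\circ$ of stabilizers of points $y\in\mathcal Y$. Choose a character $\chi$ of $T$ that is nontrivial on each nontrivial one. Let $L_\chi$ be the linearized line bundle on $G/\mathsf B$ whose fibre at $e\mathsf B$ has weight $\chi$.

For small rational $t\ge0$, the bundle $H_t=H+tL_\chi$ is ample on $Z$. Pull it back to $\mathcal Y$, and let $U_t\subset\mathcal Y$ be its semistable locus.

*Claim. For all sufficiently small rational $t>0$:*

- *(a) $Y\times\{z\}\subset U_t$;*
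- *(b) $U_t\subset U_0$;*
- *(c) every point of $U_t$ has finite stabilizer.*

For (a), inequality (3.1) and the uniform bound for $L_\chi$ show that $z$ is $H_t$-stable in $Z$ for small $t$. Pull back to $\mathcal Y$ an invariant section that does not vanish at $z$.

For (b), fix $t_0>0$ with $H_{t_0}$ ample, and a sufficiently divisible integer $e$. The ring
$$\bigoplus_{a,b\ge0}H^0(\mathcal Y,\ aeH+beH_{t_0})$$
is finitely generated. So its invariant ring has finitely many bihomogeneous generators. Each generator of nonzero degree is a section of a multiple of some $H_{t_i}$ with $t_i\in[0,t_0]$.

Take $t<t_0$ smaller than every positive $t_i$. Any monomial in the generators that is a section of a positive multiple of $H_t$ must contain a generator of nonzero degree with $t_i=0$. Such a monomial vanishes outside $U_0$. This proves (b).

For (c), suppose that some point of $U_t$ has infinite stabilizer. Then so does a point $y$ whose orbit is closed in $U_t$. Its stabilizer is reductive by Matsushima's criterion, so it contains a nontrivial torus. After translating $y$, its $G/\mathsf B$-coordinate is $e\mathsf B$, and this torus lies in $\mathsf B$. After a further translation by an element of $\mathsf B$, the torus lies in $T$.

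Thus $T'=T_y^\circ$ is nontrivial. It acts on the fibre of $H$ at $y$ by a rational character $\theta$. Since an invariant section of a multiple of $H_t$ is nonzero at $y$,
$$\theta+t\chi|_{T'}=0.$$
There are only finitely many pairs $(T',\theta)$, because $\theta$ is constant on each connected component of $\mathcal Y^{T'}$. Each pair allows at most one value of $t$. This proves the claim.

Fix such a $t$, and put $U=U_t$ and
$$Q=\operatorname{Proj}\bigoplus_kH^0(\mathcal Y,kH_t)^G,$$
where $k$ runs over the multiples of a sufficiently divisible integer. By (c), the good quotient $q:U\to Q$ is a geometric quotient. The variety $Q$ is normal, and the natural morphism $h:Q\to X$ is projective. It is surjective by (a).

Moreover, $h_*\mathcal O_Q=\mathcal O_X$. Indeed, an element of $\mathcal O(Q)=\mathcal O(U)^G$ is integral over $\mathcal O(X)$, because $h$ is proper. It is therefore regular on the normal variety $\mathcal Y$, and so lies in $\mathcal O(\mathcal Y)^G=\mathcal O(X)$.

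**Step 4. An invariant regular sub-lc form on $U$.** Choose a multiple $k$ of $m$ and a finite-dimensional subspace of $H^0(\mathcal Y,kH)^G$ with no base points on $U_0$. Let $\tau$ be a general element of this subspace. By the definition of $H$,
$$s=\sigma^{k/m}\tau\in H^0(\mathcal Y,-kK_{\mathcal Y})^G.$$
We show that $s$ is sub-lc on $U_0$, and hence on $U$ by (b).

Take a resolution $W\to Y$ on which $V$ has a fixed part $F$ with snc support and a free moving part. Since $s_0\in V$ is sub-lc, the coefficients of $F$ are at most $m$. On $W\times Z$,
$$\Delta_s=\tfrac1m(F\times Z)+\tfrac1m\mathcal M+\tfrac1k\operatorname{div}\tau,$$
where $\mathcal M$ is the universal member of the moving part.

The divisor $\mathcal M$ is smooth over $W$: it is a bundle of hyperplanes in $\mathbb P(V)$, multiplied by the other factors of $Z$. (It is empty if $\dim V=1$.) So $F\times Z+\mathcal M$ has snc support. By Bertini's theorem, over $U_0$ the displayed divisor has snc support and coefficients at most $1$.

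**Step 5. Descent to $Q$.** Let $\xi$ be the wedge product of the vector fields on $U$ induced by a basis of $\operatorname{Lie}G$. It is $G$-invariant, because the adjoint representation of a connected reductive group has trivial determinant. Generically, $\xi$ trivializes $\det T_{U/Q}$.

A form $\eta$ of weight one on $Q$ is a rational polyvector field of top degree. It therefore determines an invariant form $\xi\wedge\eta$ of weight one on $U$. Since $\mathbb C(U)^G=\mathbb C(Q)$, we can write $s=\varphi\,(\xi\wedge\eta)^k$ with $\varphi\in\mathbb C(Q)$. Put $s_Q=\varphi\,\eta^k$.

Let $y\in U$. Its stabilizer $G_y$ is finite and its orbit is closed in $U$. Luna's slice theorem [Lun73] gives a connected, locally closed, $G_y$-stable affine subvariety $S\ni y$ such that the maps
$$G\times S\to U\qquad\text{and}\qquad S/G_y\to Q$$
are étale. In particular, $S$ is normal.

The pullback of $s$ to $G\times S$ is $\xi_G^k\boxtimes(q|_S)^*s_Q$, where $\xi_G$ is a nowhere vanishing invariant top polyvector field on $G$. Hence $(q|_S)^*s_Q$ is regular and sub-lc on $S$. By Lemma 2.2(1), the pullback of $s_Q$ to $S/G_y$ is regular and sub-lc. Both properties are étale local, so they hold for $s_Q$ near $q(y)$.

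Thus $Q$ is of Calabi–Yau type. By Theorem 2.3, so is $X$. ∎

### Proof of Corollary A′

Put $X=Y^{ss}(L)/\!/G$. We may assume that $\dim X>0$. After replacing $L$ by a power, the ring $\bigoplus_kH^0(Y,kL)^G$ is the section ring of a very ample line bundle $A$ on $X$.

The affine cone over $Y$ is of lc type [Kol13, Lemma 3.1]. By Theorem A and Lemma 2.1, the cone over $(X,A)$ has a regular sub-lc form $s$, of some weight $m$. Write $s=\sum_js_j$ as a finite sum of nonzero homogeneous forms, with $s_j$ of degree $j\in\mathbb Z$.

Consider the following finite list of regular forms of degree zero:

- the forms $s_ju^{-j}$, where $j\le0$ and $u$ runs over a basis of $H^0(X,A)$;
- the forms $s_i^{\,j}s_j^{-i}$, where $i<0<j$.

In a local trivialization of $A$ with fibre coordinate $t$, we have $s_j=t^j(t\partial_t)^m\otimes\bar s_j$, with $\bar s_j$ a local regular form on $X$. In degree zero, the factor on $X$ is independent of the trivialization. So each form in the list induces a regular form on $X$.

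Let $E$ be a divisor over $X$. Trivialize $A$ at the generic point of its centre, and put $\alpha_j=a(E,\bar s_j)$. For coprime integers $p,q\ge0$, consider the monomial valuation with weight $p$ along $E$ and weight $q$ on $t$. It has a centre on the cone, and its log discrepancy with respect to $s$ is
$$\max_j\,(p\alpha_j-qj/m)\ge0.$$
By separation of convex sets, the convex hull of the points $(\alpha_j,-j/m)$ meets $\mathbb R^2_{\ge0}$.

Intersect this hull with the closed upper half-plane, and maximize the first coordinate. The maximum is nonnegative and is attained at a vertex. So it equals $\alpha_j$ for some $j\le0$, or $(j\alpha_i-i\alpha_j)/(j-i)$ for some $i<0<j$.

Each of these numbers is the log discrepancy along $E$ of a form induced from the list. In the first case we choose $u$ not vanishing on the centre of $E$. Lemma 2.1 now shows that $X$ is of Calabi–Yau type. ∎

## 4. The compactness theorem

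The idea of using bounded complements to control a sequence of valuations is due to Xu [Xu20]. We combine it with a version of the generic limits of [Kol08, dFEM11], and with the following elementary fact.

**Lemma 4.1.** *Let $y=\sum_ky_k$ be an absolutely convergent series in a finite-dimensional real vector space. Then $y$ is a nonnegative linear combination of finitely many of the $y_k$.*

*Proof.* We may assume that the $y_k$ span the space. If $y$ is outside the convex cone they generate, there is a nonzero linear form $\ell$ with $\ell(y)\le0\le\ell(y_k)$ for all $k$. Summing shows that every $\ell(y_k)$ is zero, a contradiction. ∎

Let $x$ be a closed point of a klt variety $X$, with local ring $(\mathcal O,\mathfrak m)$. Write $\operatorname{lct}$ for the log canonical threshold at $x$. We use the following known results.

- **(L1)** For nonzero ideals in $\mathfrak m$, we have $\operatorname{lct}(\mathfrak a+\mathfrak b)\le\operatorname{lct}(\mathfrak a)+\operatorname{lct}(\mathfrak b)$. This follows from the summation formula for multiplier ideals [Tak06].
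- **(L2)** In an algebraic family of $\mathfrak m$-primary ideals, the condition $\operatorname{lct}\ge c$ is Zariski open [Blu18, Appendix A].
- **(L3)** The thresholds of ideals of $\mathcal O$ satisfy the ascending chain condition [HMX14, Theorem 1.1].
- **(L4)** Log discrepancies and thresholds are defined on $\widehat X=\operatorname{Spec}\widehat{\mathcal O}$, and log canonicity can be checked on any log resolution. A log resolution over $X$ pulls back to one over $\widehat X$. For an ideal $\mathfrak a\subset\widehat{\mathfrak m}$, we have $\operatorname{lct}(\mathfrak a)=\inf_k\operatorname{lct}(\mathfrak a+\widehat{\mathfrak m}^k)$. See [dFEM11, §2].
- **(L5)** There is an integer $n_0$, depending only on $\dim X$, with the following property [Bir19, Theorem 1.8]. Let $X'\to X$ be projective and birational, with $X'$ of Fano type over $X$. Let $E$ be a reduced divisor such that $(X',E)$ is lc and $-(K_{X'}+E)$ is nef over $X$. Then over a neighbourhood of $x$ there is $\Lambda'\ge E$ with $(X',\Lambda')$ lc and $n_0(K_{X'}+\Lambda')\sim0$.

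### Proof of Theorem C

For each $M$, choose $m_M$ such that $m_MD_j$ is Cartier for all $j\le M$. Put
$$\mathfrak b_M=\sum_{j\le M}\mathcal O_X(-m_MD_j).$$
Then $\operatorname{ord}_E(\mathfrak b_M)/m_M=\min_{j\le M}\operatorname{ord}_E(D_j)$. We must show that $(X,\mathfrak b_M^{1/m_M})$ is lc for some $M$.

Suppose not. The non-lc loci form a decreasing sequence of nonempty closed sets, so they contain a common closed point $x$. We work near $x$.

**Step 1. Bounded complements.** We construct an integer $N$ and, for each $M$, an element $g_M\in\mathfrak m$ and a divisor $E_M$ whose centre contains $x$, such that
$$\operatorname{lct}(g_M)\ge\frac1N,\qquad \frac{\operatorname{ord}_{E_M}(g_M)}N=A_X(E_M)<\min_{j\le M}\operatorname{ord}_{E_M}(D_j).\tag{4.1}$$

Let $E=E_M$ compute $\operatorname{lct}(\mathfrak b_M)$. The strict inequality in (4.1) then holds. General members of $\mathfrak b_M$ give a $\mathbb Q$-divisor $\Gamma\ge0$ such that $(X,\Gamma)$ is lc near $x$ and $E$ has log discrepancy zero.

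If $E$ lies on $X$, put $X'=X$. Otherwise apply [BCHM10, Corollary 1.4.3] to the klt pair $(X,(1-\epsilon)\Gamma)$. This gives a projective birational morphism $X'\to X$, with $X'$ $\mathbb Q$-factorial and klt, whose only exceptional divisor is $E$. Since $X$ is $\mathbb Q$-factorial, $-E$ is ample over $X$.

In both cases $(X',E)$ is lc, and
$$-(K_{X'}+E)\equiv_X-A_X(E)\,E$$
is ample over $X$. In particular, $X'$ is of Fano type over $X$.

Apply (L5) and push forward. We obtain a pair $(X,\Lambda)$ that is lc near $x$, with $n_0(K_X+\Lambda)\sim0$, for which $E$ has log discrepancy zero. Let $N$ be $n_0$ times the Cartier index of $K_X$. Then $N\Lambda=\operatorname{div}(g_M)$ near $x$ for some $g_M\in\mathfrak m$, and (4.1) holds.

**Step 2. A formal limit.** We construct $g\in\widehat{\mathfrak m}$ with $\operatorname{lct}(g)\ge1/N$ and with the following property.

$(*)$ *For every $k$, every Zariski neighbourhood of the image of $g$ in $\mathfrak m/\mathfrak m^k$ contains the image of $g_M$ for infinitely many $M$.*

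By (L2), the set
$$O_k=\{h\in\mathfrak m/\mathfrak m^k:\ \operatorname{lct}((h)+\mathfrak m^k)\ge1/N\}$$
is open. It contains the image of every $g_M$. Let $Z_k$ be the intersection, over all $M_0$, of the closures in $O_k$ of the sets $\{g_M:M\ge M_0\}$. It is nonempty by Noetherianity, and truncation maps $Z_{k+1}$ into $Z_k$.

Since $\mathbb C$ is uncountable, a decreasing sequence of nonempty constructible sets has nonempty intersection. So the sets
$$Z_k'=\bigcap_{l\ge k}\operatorname{im}(Z_l\to Z_k)$$
are nonempty. The same fact, applied to fibres, shows that $Z'_{k+1}\to Z'_k$ is surjective.

Choose $g\in\varprojlim Z_k'$. It satisfies $(*)$ by construction, and $\operatorname{lct}(g)\ge1/N$ by (L4). In particular, $g\ne0$.

**Step 3. The lc places of the limit.** We show that there is an $M$ such that, for all divisors $E$ over $\widehat X$,
$$\operatorname{ord}_E(g)=N\,A(E)\quad\Longrightarrow\quad\min_{j\le M}\operatorname{ord}_E(D_j)\le A(E).\tag{4.2}$$

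Each pair $(X,\sum_{j\le J}\lambda_jD_j)$ is lc. By (L4), the hypothesis of the theorem therefore also holds for divisors over $\widehat X$.

Fix a log resolution of $(\widehat X,\operatorname{div}g)$. Every divisor with $\operatorname{ord}_E(g)=N\,A(E)$ is monomial at the generic point of a stratum of the snc divisor on this resolution [JM12, §5]. There are finitely many strata, so it suffices to treat one. Let it be a component of $F_1\cap\dots\cap F_r$.

For $\alpha\in\mathbb R^r_{\ge0}$, let $v_\alpha$ be the monomial valuation with weights $\alpha$. Put $a=(A(F_1),\dots,A(F_r))$. Then
$$A(v_\alpha)=\langle\alpha,a\rangle,\qquad v_\alpha(D_j)=\min_{p\in\Pi_j}\langle\alpha,p\rangle,$$
where $\Pi_j\subset\mathbb R^r_{\ge0}$ is the Newton polyhedron of $D_j$ at the stratum.

The hypothesis gives $\sum_{j\le J}\lambda_jv_\alpha(D_j)\le\langle\alpha,a\rangle$ for rational $\alpha\ge0$, and hence for all $\alpha\ge0$. This says that $a\in\sum_{j\le J}\lambda_j\Pi_j$. Write
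$$a=\sum_{j\le J}\lambda_jp_{j,J},\qquad p_{j,J}\in\Pi_j.$$
Coordinatewise, $0\le p_{j,J}\le a/\lambda_j$. Passing to a diagonal subsequence as $J\to\infty$, we get points $p_j\in\Pi_j$ with
$$p:=\sum_j\lambda_jp_j\le a.$$

By Lemma 4.1, applied to the vectors $\lambda_j(p_j,1)$, the point $p$ lies in the convex hull of $p_1,\dots,p_M$ for some $M$. For every $\alpha\ge0$, it follows that
$$\min_{j\le M}v_\alpha(D_j)\le\langle\alpha,p\rangle\le A(v_\alpha).$$
This proves (4.2).

**Step 4. The contradiction.** Fix $M$ as in (4.2), and write $\mathfrak b=\mathfrak b_M$ and $m=m_M$. Take a common log resolution of $g$ and $\mathfrak b$ over $\widehat X$.

Each of the finitely many components $E$ of its snc divisor satisfies $\operatorname{ord}_E(g)/N\le A(E)$. When equality holds, it also satisfies $\operatorname{ord}_E(\mathfrak b)/m\le A(E)$. Hence
$$\big(\widehat X,\ g^{(1-\delta)/N}\,\mathfrak b^{\delta/m}\big)$$
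is lc for a small rational $\delta>0$.

Choose positive integers $u,w$ and a rational number $c$ with $cu=(1-\delta)/N$ and $cw=\delta/m$. Then $\operatorname{lct}(g^u\mathfrak b^w)\ge c$.

By (L2), for each $k$ the condition $\operatorname{lct}(h^u\mathfrak b^w+\mathfrak m^k)\ge c$ defines an open neighbourhood of $g$ in $\mathfrak m/\mathfrak m^k$. By $(*)$, this condition holds for $h=g_{M_k}$ with some $M_k\ge M$. Therefore
$$c-\frac{\operatorname{lct}(\mathfrak m)}k\ \le\ \operatorname{lct}(g_{M_k}^u\mathfrak b^w)\ <\ c.$$
The first inequality is (L1). The second holds because, for $E=E_{M_k}$, (4.1) gives
$$c\operatorname{ord}_E(g_{M_k}^u\mathfrak b^w)=(1-\delta)A_X(E)+\delta\min_{j\le M}\operatorname{ord}_E(D_j)>A_X(E).$$

These thresholds converge to $c$ strictly from below. This contradicts (L3). ∎

Theorem C has the following consequence on arbitrary normal varieties.

**Corollary 4.2.** *Let $X$ be normal and let $B\ge0$ be a $\mathbb Q$-divisor. For $j\ge 1$, let $\Delta_j\ge B$ be $\mathbb Q$-divisors with $K_X+\Delta_j\sim_{\mathbb Q}0$, and let $\lambda_j>0$ satisfy $\sum\lambda_j=1$. Suppose that*
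$$\liminf_{J\to\infty}\sum_{j\le J}\lambda_j\,a(E,\Delta_j)\ge0$$
*for every $E$ over $X$. Then there is a $\mathbb Q$-divisor $\Theta\ge B$ with $(X,\Theta)$ lc and $K_X+\Theta\sim_{\mathbb Q}0$.*

*Proof.* By [BCHM10], a resolution of $X$ has a minimal model $\nu:X'\to X$ over $X$. The variety $X'$ is $\mathbb Q$-factorial and terminal, and $K_{X'}$ is $\nu$-nef.

Write $K_{X'}+D_j=\nu^*(K_X+\Delta_j)$. The divisor $-D_j$ is $\nu$-nef and $\nu_*D_j\ge0$. So $D_j\ge0$ by the negativity lemma [KM98, 3.39].

Since $a(E,\Delta_j)=A_{X'}(E)-\operatorname{ord}_E(D_j)$, Theorem C applies on $X'$. It gives an $M$ with $\max_{j\le M}a(E,\Delta_j)\ge0$ for all $E$. Lemma 2.1 then produces $\Theta$. Finally $\Theta\ge B$, because every $\Delta_j\ge B$. ∎

## 5. Endomorphisms

Let $X,f,R,B$ be as in Theorem B. We may assume that $n=\dim X>0$. The morphism $f$ is finite; let $d$ be its degree.

Choose a very ample divisor $H$ and a rational number $\rho\in(0,1)$ such that $\rho f^*H-H$ is nef. Then $\rho^kf^{k*}H-H$ is nef for every $k\ge1$. For a Weil $\mathbb R$-divisor $D$ with positive and negative parts $D^\pm$, put
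$$PD=\tfrac1df_*D,\qquad\deg D=D\cdot H^{n-1},\qquad\|D\|=\deg D^++\deg D^-.$$
The operator $P$ preserves effectivity and $\mathbb Q$-linear equivalence, and $Pf^*=\mathrm{id}$.

Fix a finite morphism $\pi:X\to\mathbb P^n$ with $\pi^*\mathcal O(1)=\mathcal O_X(H)$.

**Lemma 5.1.** *Let $\mu:W\to X$ be a projective resolution and let $L$ be an ample divisor on $W$. Put $C_W=\mu^*H\cdot L^{n-1}$.*

1. *If $D\ge0$ is a Weil $\mathbb R$-divisor, then $\mu_*^{-1}D\cdot L^{n-1}\le C_W\deg D$.*
2. *If $\Gamma$ is $\mathbb R$-Cartier and $E\subset W$ is a prime divisor, then $|\operatorname{ord}_E\Gamma|\le C_W\|\Gamma\|$.*
3. *For every Weil $\mathbb R$-divisor $D$, we have $\|P^kD\|\le\rho^k(H^n)\|D\|$.*

*Proof.* For $D\ge0$, put $D^\sharp=\pi^*\pi_*D$. This divisor is $\mathbb R$-Cartier, and $D\le D^\sharp\equiv(\deg D)H$. So $\mu^*D^\sharp$ is effective of $L$-degree $C_W\deg D$. This proves (1). Since $\pm\Gamma\le(\Gamma^\pm)^\sharp$, it also proves (2).

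For (3), we may assume that $D\ge0$. Then
$$d^k\deg P^kD=D\cdot(f^{k*}H)^{n-1}\le(\deg D)\,H\cdot(f^{k*}H)^{n-1}\le(\deg D)\,\rho^kd^k(H^n).\qquad ∎$$

We need convergence up to linear equivalence, and not only numerical equivalence.

**Lemma 5.2.** *On $\operatorname{Cl}(X)_{\mathbb Q}$, the operator $P$ is annihilated by a nonzero rational polynomial whose roots all have modulus less than one.*

*Proof.* Take $\mu:W\to X$ and $L$ as above, with $L$ effective. Choose a smooth projective variety $W'$, a birational morphism $u:W'\to W$, and a morphism $g:W'\to W$ such that $\mu g=f\mu u$.

Put $\Psi=g_*u^*$. The map $\mu_*:\operatorname{Pic}(W)\to\operatorname{Cl}(X)$ is surjective, and $\mu_*\Psi=f_*\mu_*$. The operator $\Psi$ preserves $\operatorname{Pic}^0(W)$, so $P$ preserves
$$C^0=\mu_*\operatorname{Pic}^0(W)_{\mathbb Q}.$$
It suffices to find suitable polynomials for $\operatorname{Cl}(X)_{\mathbb Q}/C^0$ and for $C^0$, and to multiply them.

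The space $\operatorname{Cl}(X)_{\mathbb Q}/C^0$ is a quotient of $\operatorname{NS}(W)_{\mathbb Q}$, so it is finite-dimensional. For $D\ge0$, the strict transforms of $P^kD$ are effective, and their $L$-degrees tend to zero by Lemma 5.1. Their classes therefore tend to zero in $\operatorname{NS}(W)_{\mathbb R}$. Hence $P^k\to0$ on the quotient, and we take its characteristic polynomial.

On $\operatorname{Pic}^0(W)=H^1(W,\mathbb R)/H^1(W,\mathbb Z)$, the operator $\Psi$ is induced by $g_*u^*$ on $H^1$. By the Cayley–Hamilton theorem, it remains to bound the eigenvalues of $\Psi/d$ on $H^1(W,\mathbb C)$.

Since $g_*g^*=d$, the inverse of $\Psi/d$ on this space is $(u^*)^{-1}g^*$. By the Hodge decomposition, it is enough to show the following: if $\theta\ne0$ is a holomorphic one-form on $W$ and $f^*\theta=\gamma\theta$ as rational forms, then $|\gamma|>1$.

Let $\omega$ be the Fubini–Study form representing $H$, and put
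$$I=\int_Wi\theta\wedge\bar\theta\wedge(\mu^*\omega)^{n-1}>0.$$
The form $i\theta\wedge\bar\theta$ is bounded above by a constant $C$ times a Kähler form representing $L$. Changing variables by $f^k$ gives
$$d^kI=|\gamma|^{2k}\int_Wi\theta\wedge\bar\theta\wedge(\mu^*f^{k*}\omega)^{n-1}\le C|\gamma|^{2k}\,d^k\deg P^k(\mu_*L).$$
By Lemma 5.1(3), $I=O(|\gamma|^{2k}\rho^k)$ as $k\to\infty$. Thus $|\gamma|^2\ge1/\rho>1$. ∎

### Proof of Theorem B

For $k\ge1$, put $T_k=P^k(R+B-f^*B)\ge0$. By Lemma 5.1(3), the series
$$B_\infty=B+\sum_{k\ge1}T_k$$
converges in the completion of the space of Weil $\mathbb R$-divisors with respect to $\|\cdot\|$. We describe $B_\infty$ in two ways.

**Step 1. $B_\infty$ is a limit of sub-lc divisors.** Pull back by $\pi$ the torus-invariant form of weight one on $\mathbb P^n$. By Lemma 2.2(1), this gives a sub-lc divisor $\Gamma_0$ with $K_X+\Gamma_0\sim0$. It need not be effective.

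Define $\Gamma_{k+1}=P(\Gamma_k+R)$. By Lemma 2.2(2), every $\Gamma_k$ is sub-lc and satisfies $K_X+\Gamma_k\sim_{\mathbb Q}0$. Since $P(B+R)=B+T_1$, induction gives
$$\Gamma_k=B+T_1+\dots+T_k+P^k(\Gamma_0-B).$$
Hence $\Gamma_k\to B_\infty$.

**Step 2. $B_\infty$ is an average of effective anticanonical divisors.** Let $\kappa=-[K_X+B]\in\operatorname{Cl}(X)_{\mathbb Q}$. The ramification formula gives
$$[T_k]=P^{k-1}\kappa-P^k\kappa.$$
By Lemma 5.2, the classes $P^k\kappa$ span a finite-dimensional space and tend to zero exponentially. So $\sum_k[T_k]=\kappa$, with absolute convergence.

Let $\mathcal C$ be the countable set of finitely supported sequences $c=(c_k)$ of nonnegative rational numbers such that $\sum_kc_k[T_k]=\kappa$. Each $c\in\mathcal C$ gives a $\mathbb Q$-divisor
$$\Delta_c=B+\sum_kc_kT_k\ge B,\qquad K_X+\Delta_c\sim_{\mathbb Q}0.$$

Consider the functions $\lambda:\mathcal C\to[0,1]$ satisfying
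$$\sum_c\lambda_c\le1\qquad\text{and}\qquad\sum_c\lambda_cc_k\le1\ \text{ for all }k.$$
The pointwise supremum of a chain of such functions satisfies the same inequalities. By Zorn's lemma, there is a maximal one, $\lambda$.

Put $t=1-\sum_c\lambda_c$ and $b_k=1-\sum_c\lambda_cc_k$. By absolute convergence,
$$\sum_kb_k[T_k]=t\kappa.\tag{5.1}$$

Suppose that $t>0$. By Lemma 4.1, $\kappa$ is a finite nonnegative combination of classes $[T_k]$ with $b_k>0$. All these classes are rational, so the coefficients can be chosen rational. We obtain some $c\in\mathcal C$ supported on indices with $b_k>0$. Then $\lambda_c$ can be increased slightly, contradicting maximality.

So $t=0$. Taking degrees in (5.1) gives $b_kT_k=0$ for every $k$. Enumerate the $c$ with $\lambda_c>0$; if there are only finitely many, split one weight into infinitely many positive parts. We obtain
$$B_\infty=\sum_{j\ge1}\lambda_j\Delta_j,\qquad\lambda_j>0,\qquad\sum_j\lambda_j=1.$$

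**Step 3. Conclusion.** The divisor
$$\Xi_J=\sum_{j\le J}\lambda_j(\Delta_j-\Gamma_J)$$
is a real combination of principal divisors. By Steps 1 and 2, $\|\Xi_J\|\to0$.

Let $E$ be a prime divisor over $X$, and choose a resolution $W$ containing it. Since $\Gamma_J$ is sub-lc, Lemma 5.1(2) gives
$$\sum_{j\le J}\lambda_j\,a(E,\Delta_j)=\Big(\sum_{j\le J}\lambda_j\Big)a(E,\Gamma_J)-\operatorname{ord}_E\Xi_J\ \ge\ -C_W\|\Xi_J\|.$$
The right-hand side tends to zero. Corollary 4.2 now gives the required $\Theta$. ∎

## References

- [Amb05] F. Ambro, *The moduli b-divisor of an lc-trivial fibration*, Compos. Math. 141 (2005).
- [BCHM10] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
- [BFMT25] B. Bakker, S. Filipazzi, M. Mauri, J. Tsimerman, *Baily–Borel compactifications of period images and the b-semiampleness conjecture*, arXiv:2508.19215.
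- [BG17] A. Broustet, Y. Gongyo, *Remarks on log Calabi–Yau structure of varieties admitting polarized endomorphisms*, Taiwanese J. Math. 21 (2017).
- [BGLM24] L. Braun, D. Greb, K. Langlois, J. Moraga, *Reductive quotients of klt singularities*, Invent. Math. 237 (2024); arXiv:2111.02812.
- [Bir19] C. Birkar, *Anti-pluricanonical systems on Fano varieties*, Ann. of Math. 190 (2019).
- [Blu18] H. Blum, *Existence of valuations with smallest normalized volume*, Compos. Math. 154 (2018).
- [Bou87] J.-F. Boutot, *Singularités rationnelles et quotients par les groupes réductifs*, Invent. Math. 88 (1987).
- [CZ25] W. Chang, D.-Q. Zhang, *Log Calabi–Yau structure of algebraic varieties admitting a polarized endomorphism*, arXiv:2509.17927.
- [dFEM11] T. de Fernex, L. Ein, M. Mustaţă, *Log canonical thresholds on varieties with bounded singularities*, in Classification of Algebraic Varieties, EMS, 2011.
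- [DH98] I. Dolgachev, Y. Hu, *Variation of geometric invariant theory quotients*, Publ. Math. IHÉS 87 (1998).
- [FG12] O. Fujino, Y. Gongyo, *On canonical bundle formulas and subadjunctions*, Michigan Math. J. 61 (2012).
- [Fuj99] O. Fujino, *Applications of Kawamata's positivity theorem*, Proc. Japan Acad. Ser. A 75 (1999).
- [GM22] C. Godfrey, T. Murayama, *Pure subrings of Du Bois singularities are Du Bois singularities*, preprint, 2022.
- [HLS26] Z. Hu, K. Liu, Y. Shen, *Semiampleness of Hodge line bundles and b-semiampleness of the moduli part*, arXiv:2611.12744.
- [HMX14] C. Hacon, J. McKernan, C. Xu, *ACC for log canonical thresholds*, Ann. of Math. 180 (2014).
- [JM12] M. Jonsson, M. Mustaţă, *Valuations and asymptotic invariants for sequences of ideals*, Ann. Inst. Fourier 62 (2012).
- [KM98] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge Univ. Press, 1998.
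- [Kol08] J. Kollár, *Which powers of holomorphic functions are integrable?*, arXiv:0805.0756.
- [Kol13] J. Kollár, *Singularities of the Minimal Model Program*, Cambridge Univ. Press, 2013.
- [Lun73] D. Luna, *Slices étales*, Mém. Soc. Math. France 33 (1973).
- [Men23] S. Meng, *Log Calabi–Yau structure of projective threefolds admitting polarized endomorphisms*, IMRN (2023); arXiv:2204.11244.
- [MFK94] D. Mumford, J. Fogarty, F. Kirwan, *Geometric Invariant Theory*, 3rd ed., Springer, 1994.
- [Tak06] S. Takagi, *Formulas for multiplier ideals on singular varieties*, Amer. J. Math. 128 (2006).
- [Tha96] M. Thaddeus, *Geometric invariant theory and flips*, J. Amer. Math. Soc. 9 (1996).
- [TY] S. Takagi, T. Yamaguchi, *On the behavior of adjoint ideals under pure morphisms*, preprint.
- [Xu20] C. Xu, *A minimizing valuation is quasi-monomial*, Ann. of Math. 191 (2020).
- [Yos21] S. Yoshikawa, *Structure of Fano fibrations of varieties admitting an int-amplified endomorphism*, Adv. Math. 391 (2021).
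- [Yos26] S. Yoshikawa, *Construction of log Calabi–Yau boundaries from int-amplified endomorphisms*, arXiv:2610.09437.
- [Zhu24] Z. Zhuang, *Direct summands of klt singularities*, Invent. Math. 237 (2024); arXiv:2208.12418.
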